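# Blow-up rate and location of the peaks for almost critical Pucci equations in bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe all unbounded sequences of positive solutions of the Lane–Emden Dirichlet problem for Pucci's operators in a smooth bounded domain, as the exponent increases to the critical one. No symmetry or energy bound is assumed. The solutions have finitely many interior peaks, whose positions and blow-up rate are governed by a nonlinear Green function. Conversely, we construct concentrating solutions, in particular in every domain with nonzero Euler characteristic.

**MSC 2020:** 35J60; 35B44; 35B33

**Keywords:** Pucci's operators; critical exponent; blow-up rate; Robin function.

## 1. Introduction

For the Laplacian, the Green function of the domain determines where and how fast almost critical solutions of the Lane–Emden problem blow up. We prove that the same holds for Pucci's operators, which have no variational structure and no Green representation formula.

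We consider positive classical solutions of
$$
-F(D^2u)=u^p\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{1.1}
$$
where $\Omega\subset\mathbb R^N$, $N\ge3$, is a bounded $C^3$ domain and $F=\mathcal M^\pm_{\lambda,\Lambda}$. In terms of the eigenvalues $\mu_i$ of $D^2u$,
$$
F(D^2u)=\sum_i\varphi(\mu_i),\qquad \varphi(t)=at\ \text{ for }t\ge0,\qquad \varphi(t)=bt\ \text{ for }t\le 0,
$$
with $(a,b)=(\Lambda,\lambda)$ for $\mathcal M^+$ and $(a,b)=(\lambda,\Lambda)$ for $\mathcal M^-$. We set $\tilde N=\frac ba(N-1)+1$ and assume $\alpha:=\tilde N-2>0$. Solutions of $F(D^2v)=0$ are called $F$-harmonic. An example is $\Phi(x)=|x|^{-\alpha}$, $x\neq0$.

Felmer and Quaas [FQ] found an exponent $p^\star$ such that (1.1) has a radial solution in a ball exactly when $1<p<p^\star$. All solutions in a ball are radial [DS]. One has $\beta:=2/(p^\star-1)<\alpha$. For $p=p^\star$ there is a positive decreasing radial entire solution $U$ with $U(0)=1$ and
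$$
r^\alpha U\to c_1>0,\qquad r^{\alpha+1}U'\to-\alpha c_1\qquad\text{as }r\to\infty .
$$
Moreover $U''<0$ on $[0,r_0)$ and $U''>0$ on $(r_0,\infty)$ for some $r_0>0$; see [FQ] and [BGLP, Section 2].

Birindelli, Galise, Leoni and Pacella [BGLP, Theorem 1.1] proved that the solution in the unit ball blows up as $p\uparrow p^\star$. Its profile is $U$ at the center and a multiple of $\Phi-1$ elsewhere. They did not determine the rate in terms of $p^\star-p$. The later papers [GILP, MNP] treat nodal solutions and weights, again in the radial setting, and [EFQ] gives subcritical solutions in perturbations of a ball. We are not aware of an earlier result on the rate, or on blow-up in other domains, when $\lambda<\Lambda$.

To state our results, let $\sigma_m$ be the nonnegative root of $\sigma(\sigma+\alpha)=\frac ba\, m(m+N-2)$. Then $\sigma_1=1$, and we fix $\sigma\in(1,\sigma_2)$. Let $\mathcal P_k$ be the set of $P=(d,\xi)\in(0,\infty)^k\times\Omega^k$ with distinct $\xi_j$. For each $P$ there is a unique $F$-harmonic function $G_P$ in $\Omega\setminus\{\xi_1,\dots,\xi_k\}$, vanishing on $\partial\Omega$, such that near each $\xi_j$
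$$
G_P(x)=d_j^{\alpha-\beta}\,\Phi(x-\xi_j)-R_j(P)+E_j(P)\cdot(x-\xi_j)+O(|x-\xi_j|^\sigma) \tag{1.2}
$$
for some $R_j(P)\in\mathbb R$ and $E_j(P)\in\mathbb R^N$. Uniqueness follows by comparing one such function with $1+\eta$ times another. Existence, and the continuity of $R_j$ and $E_j$, are proved in Proposition 4.1. For $k=1$ and $d=1$ we write $R(\xi)$ and $E(\xi)$. By comparison, $R\ge(\operatorname{diam}\Omega)^{-\alpha}$.

Put $A=b$, $w=r_0^{\tilde N-N}r^{N-1}$ for $r<r_0$, and $A=a$, $w=r^{\alpha+1}$ for $r\ge r_0$. The constant
$$
K=\frac1{\alpha(\alpha-\beta)c_1}\int_0^\infty\frac wA\,U^{p^\star}(\beta U+rU')\log U\,dr
$$
will be shown to be positive. Throughout, $p_n=p^\star-\varepsilon_n$ with $0\le\varepsilon_n\to0$, and $\beta_n=2/(p_n-1)$.

**Theorem 1.1.** *Let $u_n$ be positive solutions of (1.1) with $p=p_n$ and $M_n=\|u_n\|_\infty\to\infty$. Along a subsequence there are $k\ge1$, $P=(d,\xi)\in\mathcal P_k$ with $\min_j d_j=1$, and local maximum points $x_{j,n}\to\xi_j$ such that, with $\delta_{j,n}=u_n(x_{j,n})^{-1/\beta_n}$:*

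*i) $M_n^{1/\beta}\delta_{j,n}\to d_j$, and $\delta_{j,n}^{\beta_n}u_n(x_{j,n}+\delta_{j,n}\,\cdot)\to U$ in $C^2_{\rm loc}(\mathbb R^N)$;*

*ii) $M_n^{\alpha/\beta-1}u_n\to c_1G_P$ in $C^2_{\rm loc}(\overline\Omega\setminus\{\xi_1,\dots,\xi_k\})$;*

*iii) for every $j$,*
$$
E_j(P)=0,\qquad \lim_{n\to\infty}\varepsilon_nM_n^{\alpha/\beta}=\frac{c_1}K\,d_j^{\beta}R_j(P);
$$

*iv) $\int_\Omega u_n^{N/\beta_n}\to k\int_{\mathbb R^N}U^{N/\beta}$.*

If instead $M_n$ is bounded, a subsequence converges to a positive solution with $p=p^\star$, because the ABP estimate gives $M_n\ge c>0$. Thus every sequence of solutions is covered.

For the converse, define
$$
\Psi(P)=\big(d_j^\beta R_j(P)-1,\ E_j(P)\big)_{j=1,\dots,k}.
$$
When the limit in iii) is positive, iii) says that $\Psi(td,\xi)=0$ for some $t>0$.

**Theorem 1.2.** *Let $\mathcal O\Subset\mathcal P_k$ be open, with $\Psi\ne0$ on $\partial\mathcal O$ and $\deg(\Psi,\mathcal O,0)\neq0$. For every small $\varepsilon>0$, problem (1.1) with $p=p^\star-\varepsilon$ has a positive solution $u_\varepsilon$ with the following property. Every sequence $\varepsilon\to0$ has a subsequence along which, for some zero $P=(d,\xi)\in\mathcal O$ of $\Psi$, the solutions blow up exactly at $\xi_1,\dots,\xi_k$, and $(K\varepsilon/c_1)^{\beta/\alpha-1}u_\varepsilon\to c_1G_P$ away from these points.*

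**Corollary 1.3.** *i) If $\Omega$ has Euler characteristic $\chi(\Omega)\ne0$, for instance if it is convex, there are solutions $u_\varepsilon$ for all small $\varepsilon>0$ which, along subsequences, blow up at a single point $\xi$, with*
$$
E(\xi)=0,\qquad \varepsilon\,\|u_\varepsilon\|_\infty^{\frac{(p^\star-1)(\tilde N-2)}2}\to\frac{c_1}K\,R(\xi)>0. \tag{1.3}
$$

*ii) If $\Omega$ is convex and symmetric about the coordinate hyperplanes, then $k=1$ and $\xi_1=0$ in Theorem 1.1.*

*iii) If $\Omega$ is sufficiently $C^3$-close to a ball, there is no positive solution for $p=p^\star$. Every sequence of positive solutions with $\varepsilon_n\to0$ blows up, and along subsequences $k=1$ and (1.3) holds.*

In the unit ball $R(0)=1$, so we recover [BGLP, Theorem 1.1] together with the exact rate. When $\lambda=\Lambda$, $R$ is the Robin function and $E=-\frac12\nabla R$. Then (1.3) is the law found in [AP] for balls, conjectured in [BP] for general domains and proved in [H, R]. The case of several peaks corresponds to [BLR]. For the Laplacian, the conclusions of Corollary 1.3 iii) hold in every convex domain, by the Pohozaev identity and [GT]. We do not know whether this remains true for $\lambda<\Lambda$, or whether $E$ must vanish somewhere when $\chi(\Omega)=0$.

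Our replacement for the Pohozaev identities is Proposition 2.3: near a peak, a solution agrees with the radial solution of the same exponent up to order $\sigma>1$. This determines both the constant and the linear term in (1.2). Weighted estimates of this kind go back to Chen and Lin [CL]. The use of the sign of the constant term is due to Schoen; see [L].

As a tool we also need to identify bounded entire solutions. We use a gradient comparison in the manner of Kröger [K] and Bakry and Qian [BQ]. Shi and Zhang [SZ] recently combined such an estimate with a second rescaling for $p$-Monge–Ampère equations.

Section 2 studies $U$ and the solutions close to it. Theorem 1.1 is proved in Section 3, and Theorem 1.2 and Corollary 1.3 in Section 4.

## 2. The critical equation in $\mathbb R^N$ and its perturbations

We use freely the maximum principles, Hopf's lemma, the ABP and Harnack inequalities, and the interior and boundary $C^{1,\theta}$ and $C^{2,\theta}$ estimates [CC, SS]. We also use the Carleson estimate [BCN1]: if a positive solution of a uniformly elliptic linear equation with bounded coefficients vanishes on a smooth boundary portion, then near that portion it is bounded by a multiple of its value at a fixed interior point.

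Let $\mathcal A(X)$ be the matrix equal to $a$ on the positive eigenspaces of $X$ and to $b$ on their orthogonal complement. It is a subgradient of $\mathcal M^+$, or a supergradient of $\mathcal M^-$, and it is continuous at invertible $X$. Hence
$$
F(X)-F(Y)=\operatorname{tr}\big(\mathcal A(X,Y)(X-Y)\big),\qquad \mathcal A(X,Y)=\int_0^1\mathcal A(tX+(1-t)Y)\,dt. \tag{2.1}
$$
By comparison, if $u\ge0$ and $F(D^2u)\le0$ in $B_L(x)$, then
$$
u(y)\ge r^\alpha\Big(\min_{\partial B_r(x)}u\Big)\big(|y-x|^{-\alpha}-L^{-\alpha}\big)\qquad\text{for } r\le|y-x|<L. \tag{2.2}
$$

For a positive solution $u$ with exponent $p$, put $\delta(x)=u(x)^{-(p-1)/2}$. We use the doubling lemma [PQS]: given $x$ and $T\ge1$, the ball $\overline B_{2T\delta(x)}(x)$, if it lies in the domain, contains a point $x'$ with
$$
\delta(x')\le\delta(x),\qquad \delta\ge\delta(x')/2\ \text{ in }B_{T\delta(x')}(x').
$$
We call $x'$ a doubling point. At such a point, Harnack's inequality and (2.2) give
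$$
u(y)\ge c\,\delta(x')^{\alpha-\frac2{p-1}}\big(|y-x'|^{-\alpha}-L^{-\alpha}\big)\qquad\text{for }\delta(x')\le|y-x'|<L, \tag{2.3}
$$
whenever $B_L(x')$ lies in the domain.

In the rest of this section $p=p^\star$. Set
$$
\mathcal Ly=Ay''+\frac{b(N-1)}ry'+pU^{p-1}y=\frac Aw(wy')'+pU^{p-1}y,\qquad Z=\beta U+rU'.
$$
Then $\mathcal LU=(p-1)U^p$ and $\mathcal LZ=0$. At infinity,
$$
r^\alpha Z\to-(\alpha-\beta)c_1,\qquad r^{\alpha+1}Z'\to\alpha(\alpha-\beta)c_1. \tag{2.4}
$$

**Proposition 2.1.** *We have $K>0$ and $-p\,r_0U'(r_0)>U(r_0)$.*

*Proof.* First, $Z$ changes sign exactly once; compare [BGLP, proof of Proposition 3.5]. Indeed, $x(t)=e^{\beta t}U(e^t)$ solves an autonomous locally Lipschitz second order equation, tends to $0$ at $\pm\infty$, and satisfies $x'=r^\beta Z$. The zeros of $x'$ are therefore simple. After a second zero $t_2$, the orbit would be trapped between its earlier arc and a segment of $\{x=x(t_2),\ x'\ge0\}$. This would force $x\ge x(t_2)>0$ from then on.

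Let $X=-rU'/U$ and $J=w(U'Z-UZ')=wU^2X'$. Then $J'=(p-1)\frac wAU^pZ$ and $J(0)=J(\infty)=0$. So $\int\frac wAU^pZ=0$, and $J>0$ on $(0,\infty)$. If $\bar r$ is the zero of $Z$, we may replace $\log U$ by $\log(U/U(\bar r))$ in the definition of $K$. The integrand then becomes positive for $r\ne\bar r$.

Finally, the equation gives $(wr\varphi(U''))'=wU^p(pX-1)$, whose integral over $(0,r_0)$ vanishes. Since $X$ is strictly increasing, $pX(r_0)>1$. ∎

Let $V_n$ be the solution on $[0,\infty)$ of
$$
\varphi(V'')+\frac{b(N-1)}rV'+V_+^{p_n}=0,\qquad V(0)=1,\quad V'(0)=0.
$$
It is decreasing, so $F(D^2V_n)+(V_n)_+^{p_n}=0$ in $\mathbb R^N$. Also $V_n\to U$ in $C^2_{\rm loc}$.

**Proposition 2.2.** *If $L_n\to\infty$ and $K\varepsilon_nL_n^\alpha\to\kappa<\infty$, then*
$$
\sup_{r\le L_n}\Big|\frac{V_n(r)}{U(r)}-1+\frac\kappa{c_1}\Big(\frac r{L_n}\Big)^\alpha\Big|\to0 .
$$

*Proof.* We may assume $\varepsilon_n>0$. The function $y_n=(V_n-U)/\varepsilon_n$ has zero initial data and solves
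$$
A_ny_n''+\frac{b(N-1)}ry_n'+q_ny_n=f_n:=\frac{U^p-U^{p_n}}{\varepsilon_n},
$$
where $A_n\in[\lambda,\Lambda]$ and $q_n$ are difference quotients of $\varphi$ and of $t_+^{p_n}$. We have $A_n=b$ near $0$, and $A_n\to A$ for $r\ne r_0$. Hence $y_n\to y$ in $C^1_{\rm loc}$, where $\mathcal Ly=U^p\log U$.

Fix $\gamma\in(\beta,\alpha)$ with $\gamma p>\alpha+2$, and then a large $R$. Consider $r\in[R,L_n]$, as long as $|V_n|\le r^{-\gamma}$. While $V_n$ is convex, $-r^{\alpha+1}V_n'$ is nondecreasing, so
$$
-b(N-1)V_n'/r\ge cr^{-\alpha-2}>(V_n)_+^{p_n}. \tag{2.5}
$$
Thus strict convexity persists, and $A_n=a$. Moreover $|q_n|+|f_n|\le Cr^{-2-\nu}$ for some $\nu\in(0,\alpha)$. Integrating,
$$
|y_n'(r)|\le Cr^{-1-\nu}\big(1+\max_{[R,r]}|y_n|\big).
$$
Gronwall's lemma gives $|y_n|\le C$ and $|y_n'|\le Cr^{-1-\nu}$. Therefore $|V_n|\le U+CL_n^{-\alpha}<r^{-\gamma}$ for large $n$, and the bounds hold up to $L_n$.

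It follows that $\sup_{[0,L_n]}|y_n-y|\to0$, that $y(\infty)$ exists, and that $y'=O(r^{-1-\nu})$. Letting $r\to\infty$ in
$$
w(y'Z-yZ')=\int_0^r\frac wAU^pZ\log U
$$
and using (2.4), we get $y(\infty)=-K$. Since $V_n/U-1=\varepsilon_ny_n/U$, the claim follows. ∎

The parameter $s_n$ in the next statement is needed only in Section 4.

**Proposition 2.3.** *Let $L_n\to\infty$ and $s_n\in[0,1]$. Suppose that*
$$
F(D^2v_n)+s_nv_n^{p_n}+(1-s_n)V_n^{p_n}=0,\qquad \tfrac12U\le v_n,V_n\le2U\qquad\text{in }\overline B_{L_n},
$$
*that $v_n(0)=1$ and $\nabla v_n(0)=0$, and that $v_n\to U$ locally uniformly. Then*
$$
|v_n-V_n|\le CL_n^{-\alpha-\sigma}(1+|x|)^\sigma\quad\text{in }B_{L_n}.
$$

*Proof.* Let $Q_n=\max|v_n-V_n|(1+|x|)^{-\sigma}$ be attained at $x_n$, and suppose $Q_nL_n^{\alpha+\sigma}\to\infty$ along a subsequence. Since $|v_n-V_n|\le2U$, we have $|x_n|=o(L_n)$. By (2.1), $y_n=(v_n-V_n)/Q_n$ solves
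$$
\operatorname{tr}(\mathcal A_nD^2y_n)+s_nq_ny_n=0,\qquad \mathcal A_n=\mathcal A(D^2v_n,D^2V_n),\quad 0\le q_n\le CU^{p_n-1}.
$$
We may assume $s_n\to s$.

*Case 1: $x_n$ is bounded.* Since $v_n,V_n\to U$ in $C^2_{\rm loc}$, we have $\mathcal A_n\to\mathcal A(D^2U)$ for $|x|\ne r_0$, and $\mathcal A_n=bI$ near $0$. A subsequence of $y_n$ converges locally uniformly, and in $C^1$ near $0$, to a function $y\not\equiv0$ with
$$
|y|\le(1+|x|)^\sigma,\qquad y(0)=0,\qquad\nabla y(0)=0.
$$
The coefficient $y_m(r)$ of any spherical harmonic of degree $m$ in $y$ is a $W^{2,\infty}_{\rm loc}(0,\infty)$ solution of
$$
Ay_m''+\frac{b(N-1)}ry_m'-\frac{b\,m(m+N-2)}{r^2}y_m+spU^{p-1}y_m=0. \tag{2.6}
$$
To justify this across $r_0$, take an annulus. Approximate $-spU^{p-1}y$ and the boundary values of $y$ uniformly by finite sums of spherical harmonics. Separation of variables gives a $W^{2,\infty}$ solution $\zeta$ of the Dirichlet problem for $\operatorname{tr}(\mathcal A(D^2U)D^2\,\cdot)$ with these data. Since $(\mathcal A_n-\mathcal A(D^2U))D^2\zeta\to0$ in $L^N$, the ABP estimate for $y_n-\zeta$ shows that $y$ is a uniform limit of such functions $\zeta$. This gives (2.6).

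A solution of (2.6) that is bounded at $0$ is a multiple of the one behaving like $r^m$. So $y_m=0$ for $m=0,1$. Suppose $y_m\not\equiv0$ for some $m\ge2$, say $y_m>0$ near $0$. The function $Y=-U'>0$ solves (2.6) with $m=s=1$. Hence
$$
\big(w(y_m'Y-y_mY')\big)'=\frac wA\,y_mY\Big[b\,\frac{m(m+N-2)-(N-1)}{r^2}+(1-s)pU^{p-1}\Big].
$$
Thus $y_m$ stays positive, and the Wronskian is positive and increasing.

At infinity $rU^{p-1}$ is integrable, so (2.6) has solutions behaving, together with their derivatives, like $r^{\sigma_m}$ and $r^{-\alpha-\sigma_m}$. As $\sigma<\sigma_m$, $y_m$ is of the second kind. Then the Wronskian tends to zero, a contradiction. Hence $y\equiv0$, which is false.

*Case 2: $\rho_n=|x_n|\to\infty$.* Along a subsequence, $\rho_n^\alpha v_n(\rho_n\cdot)$ and $\rho_n^\alpha V_n(\rho_n\cdot)$ converge in $C^2_{\rm loc}(\mathbb R^N\setminus\{0\})$ to $F$-harmonic functions lying between positive multiples of $\Phi$.

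Any such function $h$ is a multiple of $\Phi$; see [ASS]. Indeed, by comparison $\max_{|x|=r}h/\Phi$ is nonincreasing and $\min_{|x|=r}h/\Phi$ is nondecreasing in $r$. They have the same limit at $r=0$, by the strong maximum principle applied to a limit of $t^\alpha h(t\,\cdot)$ as $t\to0$.

Consequently $\mathcal A_n(\rho_n\cdot)\to\mathcal A(D^2\Phi)$. Also $\rho_n^2q_n(\rho_n\cdot)\to0$. So $\rho_n^{-\sigma}y_n(\rho_n\cdot)$ subconverges to a function $y\not\equiv0$ with $|y|\le|x|^\sigma$ and $\operatorname{tr}(\mathcal A(D^2\Phi)D^2y)=0$ in $\mathbb R^N\setminus\{0\}$. Its coefficients are combinations of $r^{\sigma_m}$ and $r^{-\alpha-\sigma_m}$. None of these exponents equals $\sigma$, so $y\equiv0$, a contradiction. ∎

**Proposition 2.4.** *Let $L_n\to\infty$, and let $0<v_n\le C$ solve $-F(D^2v_n)=v_n^{p_n}$ in $B_{L_n}$. Suppose $v_n(0)=1$, $\nabla v_n(0)=0$ and $v_n\to U$ locally uniformly. Then $\varepsilon_nL_n^\alpha$ is bounded, and for some $c>0$ and all large $n$,*
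$$
\tfrac12U\le v_n,V_n\le 2U\quad\text{in }B_{cL_n}.
$$

*Proof.* Let $\rho_n\le L_n/2$ be the largest radius up to which these inequalities hold. Then $\rho_n\to\infty$. Proposition 2.2 with $\kappa=c_1$ shows that $\varepsilon_n\rho_n^\alpha$ is bounded. Suppose that along a subsequence $\rho_n/L_n\to0$ and $K\varepsilon_n\rho_n^\alpha\to\kappa\ge0$.

By Propositions 2.2 and 2.3, $z_n=\rho_n^\alpha v_n(\rho_n\cdot)$ subconverges in $B_1\setminus\{0\}$ to an $F$-harmonic function
$$
G=c_1\Phi-\kappa+O(|x|^\sigma).
$$
Applying (2.2) to $v_n$, and letting first $n$ and then $r$ tend to infinity, gives $G\ge c_1\Phi$. Put $\eta=\min_{|x|=1/2}(G-c_1\Phi)\ge0$. Comparison with $(c_1-t)\Phi+\eta$ in $B_{1/2}\setminus\{0\}$ gives $-\kappa\ge\eta$ as $t\downarrow0$. So $\kappa=\eta=0$, and $G=c_1\Phi$ by the strong maximum principle.

Since $\kappa=0$, we have $V_n/U\to1$ uniformly in $B_{\rho_n}$. By maximality of $\rho_n$ there are, along a subsequence, unit vectors $e_n\to e$ with $z_n(e_n)\to c_1/2$ or $z_n(e_n)\to2c_1$. Now
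$$
F(D^2z_n)+q_nz_n=0,\qquad q_n=\rho_n^2v_n^{p_n-1}(\rho_n\cdot).
$$
If $q_n$ is bounded near $e$ along a subsequence, Harnack's inequality makes $z_n$ equicontinuous there. Then $z_n(e_n)\to c_1$, which is false.

Otherwise there are points $x_n$ with $x_n/\rho_n\to e$ and $\delta_n:=v_n(x_n)^{-1/\beta_n}=o(\rho_n)$. We may take them to be doubling points. As $v_n\le C$, we have $\delta_n\ge c$. Hence (2.3) gives $G\ge c|x-e|^{-\alpha}$ in $B_1\setminus\{0\}$, contradicting $G=c_1\Phi$. ∎

**Proposition 2.5.** *Every bounded positive solution of $-F(D^2u)=u^{p}$ in $\mathbb R^N$ is a translate of $\mu U(\mu^{1/\beta}\cdot)$ for some $\mu>0$.*

*Proof.* **Step 1: a barrier.** Fix $r_1\in(0,r_0)$ and a large $R$. Let $\psi_0$ solve the radial equation with $\psi_0(R)=U(R)$ and $\psi_0'(R)=U'(R)-\eta$. For small $\eta>0$ it is $C^2$-close to $U$ on $[r_1,R]$.

Beyond $R$, as long as $0<\psi_0\le U$, the function $\psi_0$ is strictly convex as in (2.5), and $z=U-\psi_0$ satisfies $\mathcal Lz\ge0$. Therefore $wZ^2(z/|Z|)'$ is positive and nondecreasing. By (2.4), $z$ stays positive and cannot tend to zero at infinity. Hence $\psi_0$ vanishes at a finite radius, with negative slope.

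For $\theta<1$ close to $1$, let $\psi$ have the same data as $\psi_0$ at $r_1$ and solve
$$
\varphi(\psi'')+b(N-1)\frac{\psi'}{\varrho(r)}+\psi^p=0 .
$$
Here $\varrho=\theta r$ up to the first zero $r_*$ of $\psi''$, and $\varrho=\theta^2r$ afterwards. By continuous dependence, $\psi$ decreases to zero at a finite radius with $\psi'<0$, and $\psi''$ can vanish only near $r_0$. At such a zero, Proposition 2.1 gives
$$
(\varphi(\psi''))'=\psi^{p-1}(-pr\psi'-\psi)/r>0.
$$
So $\psi''<0$ before $r_*$, while at $r_*$ it jumps to a positive value and then stays positive.

Define $g>0$ on $[0,\psi(r_1)]$ by $g(\psi)=-\psi'$, and put $h=g^2/2$. Then $h'(\psi)=\psi''$. Thus $h$ has a concave corner at $\psi(r_*)$. At the other points of $(0,\psi(r_1))$ it is smooth and $h'\ne0$.

**Step 2: no contact.** We claim that an entire solution $0\le v<\psi(r_1)$ cannot satisfy $|\nabla v|\le g(v)$ with equality at a point. Suppose equality holds at $0$, and put $s=v(0)$. Then $s>0$, since $\nabla v(0)\neq0$. Also $s\ne\psi(r_*)$, since the $C^1$ function $|\nabla v|^2/2$ cannot touch a concave corner from below.

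Let $H=D^2v(0)$ and $e=\nabla v(0)/g(s)$. The contact gives $He=h'(s)e$. Let $\mu_1,\dots,\mu_{N-1}$ be the other eigenvalues of $H$. With $Y(x)=\nabla v(0)+Hx$, the function $\nabla v\cdot Y-|Y|^2/2-h(v)$ has a maximum at $0$. Hence
$$
\frac{v(x+tY(x))-v(x)}t-\frac{|Y|^2}2-h(v)-|x|^4
$$
has local maximum points $x_t\to0$ as $t\downarrow0$. At these points
$$
D^2v(x_t+tY(x_t))\le D^2v(x_t)+tS+o(t),\qquad S=h'H-H^2+h''g^2\,e\otimes e .
$$
Apply $F$ and use the equation and (2.1). We get $-ps^{p-1}g^2\le\operatorname{tr}(\mathcal AS)$ for a matrix $\lambda I\le\mathcal A\le\Lambda I$ with $\operatorname{tr}(\mathcal AH)=F(H)$. In an eigenbasis of $H$ containing $e$, the last equality forces $\mathcal A_{ii}\mu_i=\varphi(\mu_i)$ for every eigenvalue, including $h'\ne0$. Set
$$
T(s)=s^p+\varphi(h'(s))=b(N-1)g/\varrho .
$$
The equation gives $\sum_{i<N}\varphi(\mu_i)=-T<0$, and our inequality becomes
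$$
0\le g^2T'-h'T-\sum_{i<N}\varphi(\mu_i)\mu_i .
$$
By Cauchy–Schwarz on the negative eigenvalues, the last sum is at least $T^2/(b(N-1))$. Therefore
$$
0\le g^3\Big(\frac Tg\Big)'-\frac{T^2}{b(N-1)}=\frac{b(N-1)g^2}{\varrho^2}\Big(\frac{d\varrho}{dr}-1\Big)<0,
$$
which proves the claim.

**Step 3: solutions attaining their maximum.** Suppose $u\le u(0)=1$. For $0<\mu<\psi(r_1)$ let $u_\mu=\mu u(\mu^{1/\beta}\cdot)$. Since $\nabla u$ is bounded, $\sup(|\nabla u_\mu|-g(u_\mu))$ is continuous in $\mu$ and negative for small $\mu$. If it vanished, a limit of translates of $u_\mu$ would contradict Step 2. So it is always negative.

Let $\mu\uparrow\psi(r_1)$, $\theta\uparrow1$, $\eta\downarrow0$ and $r_1\downarrow0$, in this order. We obtain $|\nabla u|\le|U'|\circ U^{-1}(u)$. So $U^{-1}\circ u$ is $1$-Lipschitz, and hence $u\ge U$. The strong maximum principle gives $u=U$.

**Step 4: the general case.** Normalize $\sup u=1$. By Step 3, translates of $u$ along a maximizing sequence converge to $U$. Thus $u$ has local maximum points $x_n$ with $u(x_n)\to1$, about which its rescalings satisfy the hypotheses of Proposition 2.4 for any $L_n\to\infty$.

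If $u$ did not tend to zero at infinity, we could choose $y_n$ with $u(y_n)\ge c>0$ and $|y_n-x_n|\to\infty$. Taking $L_n=n|y_n-x_n|$ would give a contradiction. So $u$ attains its maximum, and Step 3 applies. ∎

**Remark 2.6.** Let $u_n$ be positive solutions with exponents $p_n$, and put $\delta_n(\cdot)=u_n^{-1/\beta_n}$. Suppose $u_n\le Cu_n(y_n)$ in $B_{t_n}(y_n)$ and $\delta_n(y_n)=o(t_n)$. By Proposition 2.5, along a subsequence there are local maximum points $x_n=y_n+O(\delta_n(y_n))$, with $\delta_n(x_n)$ comparable to $\delta_n(y_n)$, such that
$$
v_n=\delta_n(x_n)^{\beta_n}\,u_n(x_n+\delta_n(x_n)\,\cdot)\to U\quad\text{in }C^2_{\rm loc}(\mathbb R^N). \tag{2.7}
$$
Proposition 2.4 then applies with $L_n=t_n/(2\delta_n(x_n))$.

## 3. Asymptotic behavior in bounded domains

We begin with a local result.

**Proposition 3.1.** *Let $D$ be a connected open set. Let $u_n$ be positive solutions of $-F(D^2u_n)=u_n^{p_n}$, defined on any given compact subset of $D$ for large $n$. Let $\omega_n$ be the minimum of $u_n$ on a fixed closed ball in $D$.*

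*Along a subsequence, $u_n/\omega_n$ converges locally uniformly to a continuous map $G:D\to(0,\infty]$. The set $S=\{G=\infty\}$ is discrete. In $D\setminus S$ the functions $u_n$ are locally bounded, the convergence is $C^2_{\rm loc}$, and $F(D^2G)+\theta G^{p^\star}=0$ for a constant $\theta\ge0$.*

*If $\xi\in S$, then $\omega_n\to0$ and $\theta=0$. There are local maximum points $x_n\to\xi$ with $\delta_n=\delta_n(x_n)\to0$ such that (2.7) holds and $\frac12U\le v_n\le2U$ in $B_{c/\delta_n}$. The limits*
$$
m=\lim c_1\delta_n^{\alpha-\beta}/\omega_n\in(0,\infty),\qquad \tau=\lim\varepsilon_n\delta_n^{-\alpha}\in[0,\infty)
$$
*exist, and*
$$
G(x)=m\big(\Phi(x-\xi)-K\tau/c_1\big)+O(|x-\xi|^\sigma). \tag{3.1}
$$

*Proof.* By the weak Harnack inequality, the minimum of $u_n$ on any compact set with nonempty interior is comparable to $\omega_n$. We claim that
$$
\omega_n\le C\delta_n(z_n)^{\alpha-\beta_n} \tag{3.2}
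$$
whenever $z_n$ stays in a compact set and $\delta_n(z_n)\to0$. It suffices to prove this along some subsequence of any given subsequence.

Fix a small $r$. Let $y_n$ minimize $\delta_n(y)^{\alpha-\beta_n}(r-|y-z_n|)^{-\alpha}$ in $B_r(z_n)$, and put $t_n=r-|y_n-z_n|$. Then
$$
\delta_n(y_n)^{\alpha-\beta_n}t_n^{-\alpha}\le r^{-\alpha}\delta_n(z_n)^{\alpha-\beta_n}\to0 .
$$
So $\delta_n(y_n)=o(t_n)$, and by minimality $u_n\le Cu_n(y_n)$ in $B_{t_n/2}(y_n)$. By Remark 2.6, $u_n\le C\delta_n(y_n)^{\alpha-\beta_n}t_n^{-\alpha}$ at distance $ct_n$ from $y_n$. This proves (3.2).

Pass to a subsequence along which the maximum of $u_n$ on each closed ball of a countable base converges in $[0,\infty]$. There is then a closed set $S$ such that $u_n$ is locally bounded off $S$, while each $\xi\in S$ is a limit of points $y_n$ with $u_n(y_n)\to\infty$. We may take these to be doubling points.

By (2.3), $\omega_n\ge c\,\delta_n(y_n)^{\alpha-\beta_n}$. Applying (3.2) to the maximum points of $u_n$ in a fixed ball about $\xi$, we find that $\omega_n\to0$ and that $u_n\le Cu_n(y_n)$ in this ball. Remark 2.6, with $t_n$ constant, provides $x_n$ and the bounds on $v_n$. In particular $\xi$ is isolated in $S$, and $\omega_n$ is comparable to $\delta_n^{\alpha-\beta_n}$. Also $\varepsilon_n=O(\delta_n^\alpha)$, whence $\delta_n^{\beta_n-\beta}\to1$.

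A diagonal argument handles all points of $S$. Off $S$, Harnack's inequality and interior estimates give the convergence, with $\theta=\lim\omega_n^{p_n-1}$. Near $\xi$ we have $u_n/\omega_n\ge c(\delta_n+|x-x_n|)^{-\alpha}$, which gives uniform convergence with values in $(0,\infty]$. Finally, Propositions 2.2 and 2.3 with $L_n=c/\delta_n$ give (3.1). ∎

To exclude blow-up at the boundary we move planes, using normalized translations as in [BCN2]. For bounded solutions of Pucci equations see also [QS]. Write $x^l=(x',2l-x_N)$.

For $T\in(0,\infty]$, consider positive solutions $u_n$ of (1.1), with $p=p_n$, in domains $D_n$ converging locally in $C^3$ to $\{x_N>0\}$. Assume that
$$
u_n\le C_t\ \text{ on }\{\operatorname{dist}(\cdot,\partial D_n)\le t\}\qquad\text{for every }t<T. \tag{3.3}
$$
Let $\mathcal G_T$ be the set of limits $G$ given by Proposition 3.1 for such sequences. By the Carleson and boundary estimates, the convergence is locally $C^2$ in $\{0\le x_N<T\}$, and $G=0$ on $\{x_N=0\}$.

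Condition (3.3) is translation invariant. So, by a diagonal argument, every sequence of horizontal translates of $G\in\mathcal G_T$, suitably normalized, subconverges in the same sense to an element of $\mathcal G_T$.

**Proposition 3.2.** *If $G\in\mathcal G_T$, then $G(x^l)>G(x)$ for $0\le x_N<l$ and every finite $l\le T$.*

*Proof.* Suppose $\tilde G\in\mathcal G_T$ and $W=\tilde G(x^l)-\tilde G(x)\ge0$ for $0\le x_N<l$. Then $\mathcal M^-_{\lambda,\Lambda}(D^2W)\le0$ where $W$ is finite, and $W>0$ on $\{x_N=0\}$. Hence $W>0$ in the strip. If $l<T$, Hopf's lemma gives $\partial_N\tilde G>0$ on $\{x_N=l\}$. The last inequality also holds for $l=0$.

Let $l_0\le T$ be maximal such that the weak inequality holds for $G$ at all $l\le l_0$. If $l_0<T$, there are $l_j\downarrow l_0$ and points $(x_j',t_j)$ with $t_j<l_j$ at which it fails. Translate by $x_j'$, normalize, and pass to limits $\tilde G$ and $t\le l_0$. The function $\tilde G$ satisfies the weak inequality at $l_0$.

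If $t<l_0$, we get $\tilde G(0,2l_0-t)\le\tilde G(0,t)$. If $t=l_0$, we get $\partial_N\tilde G(0,l_0)\le0$. Both contradict the first paragraph. ∎

In particular, for $p=p^\star$ there is no bounded positive solution in a half-space with zero boundary values. A multiple of it would lie in $\mathcal G_\infty$, so it would increase in $x_N$. Its limit as $x_N\to\infty$ would be an entire solution independent of $x_N$, contradicting Proposition 2.5.

Now let $u_n$ be as in Theorem 1.1. For later use we allow $u_n$ to solve (1.1) in domains $\Omega_n$ converging to $\Omega$ in $C^3$.

**Proposition 3.3.** *The functions $u_n$ are uniformly bounded in a fixed neighborhood of the boundary.*

*Proof.* Let $t_n$ be the least distance of a critical point of $u_n$ from $\partial\Omega_n$. It is positive by Hopf's lemma. We claim that, for each $t<1$,
$$
t_n^{\beta_n}u_n\le C_t\quad\text{on }\{\operatorname{dist}(\cdot,\partial\Omega_n)\le t\,t_n\}. \tag{3.4}
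$$
Otherwise this set contains, along a subsequence, points $y_n$ with $\delta_n(y_n)=o(t_n)$. Extend $u_n$ by zero and apply the doubling lemma with $T_n\to\infty$ and $T_n\delta_n(y_n)=o(t_n)$. Rescaling at the doubling points gives a bounded positive solution, either in a half-space with zero boundary values or in $\mathbb R^N$. The first case has just been excluded. In the second, Proposition 2.5 yields a critical point of $u_n$ within $o(t_n)$ of $y_n$, contrary to the definition of $t_n$. This proves (3.4).

It remains to show that $\liminf t_n>0$. Suppose $t_n\to0$ along a subsequence. Rescale by $t_n$ and apply a rigid motion, so that the closest critical point becomes $e_N$ and its nearest boundary point becomes $0$. By (3.4) we obtain a limit $G\in\mathcal G_1$.

Either $G(e_N)<\infty$ and $\nabla G(e_N)=0$, or (3.1) holds at $e_N$. In both cases
$$
G((1+t)e_N)-G((1-t)e_N)=o(t)\quad\text{as }t\downarrow0.
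$$
This contradicts Proposition 3.2 with $l=1$ and Hopf's lemma. ∎

*Proof of Theorem 1.1.* Apply Proposition 3.1 in $\Omega$. By Proposition 3.3 and $M_n\to\infty$, the set $S=\{\xi_1,\dots,\xi_k\}$ is finite and nonempty. The Carleson and boundary estimates extend the convergence up to $\partial\Omega$.

The scales $\delta_{j,n}$ are mutually comparable, and the bounds on the rescaled functions give $M_n/\max_ju_n(x_{j,n})\to1$. Statement i) follows along a subsequence, and $\bar\tau=\lim\varepsilon_nM_n^{\alpha/\beta}$ exists and is finite. By (3.1), $M_n^{\alpha/\beta-1}u_n/c_1$ converges to an $F$-harmonic function that vanishes on $\partial\Omega$ and equals
$$
d_j^{\alpha-\beta}\Phi(x-\xi_j)-\frac{K\bar\tau}{c_1}\,d_j^{-\beta}+O(|x-\xi_j|^\sigma)
$$
near $\xi_j$. This function is $G_P$, and comparing with (1.2) proves ii) and iii).

The integral in iv) is scale invariant. Away from $S$ we have $u_n\to0$. Near each $\xi_j$ we use $v_n\le2U$ and dominated convergence, which applies because $\alpha>\beta$. ∎

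## 4. Existence of concentrating solutions

Fix a compact set $\mathcal K\subset\mathcal P_k$. Choose $r>0$ such that, for all $P\in\mathcal K$, the balls $\overline B_{2r}(\xi_j)$ are disjoint and contained in $\Omega$. Let $\zeta_j=\zeta(\cdot-\xi_j)$, where $\zeta\in C_c^\infty(B_{2r})$ equals $1$ on $B_r$.

For $p=p^\star-\varepsilon$, let $V$ be the radial solution of Section 2 with exponent $p$, and put
$$
\delta=\Big(\frac{K\varepsilon}{c_1}\Big)^{1/\alpha},\qquad \omega=c_1\delta^{\alpha-\frac2{p-1}},
$$
$$
W_j=\frac{(d_j\delta)^{-\frac2{p-1}}}{\omega}\,V\Big(\frac{\cdot-\xi_j}{d_j\delta}\Big),\qquad W=\sum_j\zeta_jW_j .
$$
Then $F(D^2W_j)+\omega^{p-1}(W_j)_+^p=0$. As $\varepsilon\to0$ we have $\omega\to0$ and, by Proposition 2.2,
$$
W_j\to d_j^{\alpha-\beta}\Phi(\cdot-\xi_j)-d_j^{-\beta}\quad\text{in }C^2_{\rm loc}(\mathbb R^N\setminus\{\xi_j\}), \tag{4.1}
$$
uniformly for $P\in\mathcal K$.

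For $s\in[0,1]$ and $f\in C(\overline\Omega)$, let $z$ be the viscosity solution of
$$
-F(D^2z)=\omega^{p-1}\big[s(W+f)_+^p+(1-s)W_+^p\big]\ \text{ in }\Omega,\qquad z=0\ \text{ on }\partial\Omega .
$$
For fixed $\varepsilon$, the map $(s,f,P)\mapsto z\in C^1(\overline\Omega)$ is continuous and compact. Let $\ell_j$ be the first order Taylor polynomial of $z-W_j$ at $\xi_j$, and define
$$
T_s(f,P)=z-W-\sum_j\zeta_j\ell_j,\qquad \Theta_s(f,P)=\big(-d_j^\beta\ell_j(\xi_j),\ \nabla\ell_j\big)_{j=1,\dots,k}.
$$
If $f=T_1(f,P)$ and $\Theta_1(f,P)=0$, then $z=W+f$ and $z(\xi_j)=W_j(\xi_j)>0$. In that case $u=\omega z$ is a positive solution of (1.1). Note that $T_0$ and $\Theta_0$ do not depend on $f$.

**Proposition 4.1.** *The function $G_P$ satisfying (1.2) exists, and $\Psi$ is continuous. There is a constant $C_1$ such that:*

*i) $\|T_0(P)\|_\infty\le C_1$ for all $P\in\mathcal K$ and small $\varepsilon$;*

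*ii) if $\varepsilon_n\to0$, $P_n\to P$ in $\mathcal K$, and $f_n=T_{s_n}(f_n,P_n)$ is a bounded sequence, then $\Theta_{s_n}(f_n,P_n)\to\Psi(P)$ and $\limsup\|f_n\|_\infty\le C_1$.*

*Proof.* Let $s=0$. The function $F(D^2W)+\omega^{p-1}W_+^p$ vanishes in the balls $B_r(\xi_j)$, and by (4.1) it is uniformly bounded elsewhere. Hence $|z-W|\le C$.

Let $z^*$ be the reflection of $z$ in a hyperplane through $\xi_j$. Since $W$ is radial in $B_r(\xi_j)$, the difference $z-z^*$ is bounded by $2C$ there and solves a homogeneous uniformly elliptic equation. It vanishes on the hyperplane, so the boundary Lipschitz estimate bounds its normal derivative at $\xi_j$. Thus $|\nabla z(\xi_j)|\le C$, and i) follows.

Now take a sequence as in ii), and write $(d,\xi)$ for $P_n$ until we pass to the limit. Since $f_n\in C^1$, the function $z_n$ is a classical solution. In $B_r(\xi_j)$, the function $W_j+f_n=z_n-\ell_j$ has the same Hessian as $z_n$. Moreover $f_n$ and $\nabla f_n$ vanish at $\xi_j$. Put
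$$
v_n(x)=\omega\,(d_j\delta)^{\beta_n}(W_j+f_n)(\xi_j+d_j\delta x)=V_n(x)+O(\delta^\alpha).
$$
By Proposition 2.2, the hypotheses of Proposition 2.3 hold with $L_n=\rho/\delta$, if $\rho>0$ is small enough. Hence
$$
|f_n(x)|\le C(\delta+|x-\xi_j|)^\sigma. \tag{4.2}
$$

The affine functions $\ell_j$ are bounded. Otherwise, divide $z_n=W+f_n+\sum\zeta_j\ell_j$ by their largest norm. We get a nonzero limit $\sum\zeta_j\bar\ell_j$ that is $F$-harmonic away from the $\xi_j$, affine near them, and zero on $\partial\Omega$. This contradicts the maximum principle.

So, along a subsequence, $\ell_j\to\bar\ell_j$, and $z_n$ converges uniformly away from the poles to an $F$-harmonic function $G$ vanishing on $\partial\Omega$. By (4.1) and (4.2), near $\xi_j$,
$$
G=d_j^{\alpha-\beta}\Phi(\cdot-\xi_j)-d_j^{-\beta}+\bar\ell_j+O(|x-\xi_j|^\sigma).
$$
Thus $G=G_P$, with $R_j=d_j^{-\beta}-\bar\ell_j(\xi_j)$ and $E_j=\nabla\bar\ell_j$. This means that $\Theta_{s_n}\to\Psi(P)$. By (4.2), $f_n$ converges uniformly in $\overline\Omega$, and its limit $f_P$ depends only on $P$.

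By i), this argument applies to $s_n=0$ and $f_n=T_0(P_n)$. Hence $G_P$ exists and $\|f_P\|_\infty\le C_1$, which completes ii). Finally, given $P_n\to P$, choose $\varepsilon_n\to0$ so fast that $\Theta_0(P_n)-\Psi(P_n)\to0$. Then ii) gives $\Psi(P_n)\to\Psi(P)$. ∎

*Proof of Theorem 1.2.* Take $\mathcal K=\overline{\mathcal O}$. On $\{\|f\|_\infty<C_1+1\}\times\mathcal O$ consider the compact perturbations of the identity
$$
(f,P)\mapsto\big(f-T_s(f,P),\ s\,\Theta_s(f,P)+(1-s)\Psi(P)\big),\qquad s\in[0,1].
$$
By Proposition 4.1 ii), for small $\varepsilon$ they have no zero on the boundary. By Proposition 4.1 i), the map at $s=0$ is homotopic to $(f,\Psi(P))$ through $(f-tT_0(P),\Psi(P))$.

So the Leray–Schauder degree at $s=1$ equals $\deg(\Psi,\mathcal O,0)\neq0$. A zero gives the solution $u_\varepsilon=\omega z$. Its asymptotic behavior was obtained in the proof of Proposition 4.1. ∎

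*Proof of Corollary 1.3.* i) We show that near $\partial\Omega$ the field $E$ has a positive component along the inner normal.

Let $\xi_n\to\partial\Omega$. Rescale and move the domain so that $\xi_n$ becomes $e_N$ and its nearest boundary point becomes $0$. The corresponding Green functions satisfy
$$
(\Phi(\cdot-e_N)-1)_+\le G_n\le\Phi(\cdot-e_N),
$$
so they subconverge to a positive function $G$ in the half-space. Comparing $G(x)$ with $(1+\eta)G(x^1)$ in the strip $0<x_N<1$, and letting $\eta\downarrow0$, gives $G(x^1)\ge G(x)$. The inequality is strict by the strong maximum principle.

By Hopf's lemma and $C^1$ convergence, for large $n$,
$$
G_n(x^1)-G_n(x)\ge c(1-x_N)\quad\text{on }\partial B_{1/2}(e_N)\cap\{x_N\le1\}.
$$
By (1.2), the left side is continuous in the closed half ball and vanishes on its flat part. The maximum principle extends the inequality to the half ball. Hence the $e_N$-component of the rescaled field is at least $c/2$, as required.

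Let $\Omega_t=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>t\}$. For small $t$, the Poincaré–Hopf theorem gives $\deg(E,\Omega_t,0)=(-1)^N\chi(\Omega)$. For $k=1$,
$$
\Psi(d,\xi)=\big(d^\alpha R(\xi)-1,\ d^{\alpha-\beta}E(\xi)\big).
$$
On $\mathcal O=(1/L,L)\times\Omega_t$ with $L$ large, this map is linearly homotopic to $(d-1,E(\xi))$ without zeros on $\partial\mathcal O$. So Theorem 1.2 applies, and Theorem 1.1 gives (1.3).

ii) Suppose $l=\max_j\xi_j\cdot e>0$ for some $e=\pm e_i$. The cap $\Omega\cap\{x\cdot e>l\}$ contains no pole, and its reflection lies in $\Omega$. Compare $G_P$ in the cap with $1+\eta$ times its reflection, and let $\eta\downarrow0$. We find that the reflected function is at least $G_P$.

The inequality is strict at the boundary point on the axis of direction $e$, and hence in the whole cap. Hopf's lemma at a pole on $\{x\cdot e=l\}$ then contradicts $E_j(P)=0$.

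iii) Let $\Omega_n$ converge to the unit ball in $C^3$, and let $u_n$ be positive solutions in $\Omega_n$ with exponents $p_n$. The critical problem has no solution in the ball, so $M_n\to\infty$.

Theorem 1.1 was proved for varying domains. Together with the argument in ii), it gives $k=1$ and $\varepsilon_nM_n^{\alpha/\beta}\to c_1/K>0$. Consequently, if $\Omega$ is close to the ball and $\varepsilon\ge0$ is small, every positive solution with $p=p^\star-\varepsilon$ satisfies
$$
\varepsilon>0\qquad\text{and}\qquad\int_\Omega u^{N(p-1)/2}<\frac32\int_{\mathbb R^N}U^{N/\beta}.
$$
The first inequality excludes solutions at $p^\star$, and so forces blow-up. The second forces $k=1$, by Theorem 1.1 iv). ∎
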